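\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[vmargin=1in,hmargin=1.2in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CAT}{CAT}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\cC{\mathcal{C}}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}
\newcommand\cY{\mathcal{Y}}
\newcommand\tZ{\widetilde{Z}}
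\newcommand\oS{\overline{S}}
\newcommand\oM{\overline{\mathcal{M}}}

\title[A universal cover with no holomorphic functions]{A projective surface whose universal cover has no holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shafarevich asked whether the universal cover of a smooth complex projective variety is holomorphically
convex. This was recently shown to be false. We prove that the weakest form of it fails too: there is a
smooth projective surface with infinite fundamental group whose universal cover has no nonconstant
holomorphic functions. Its fundamental group is Gromov hyperbolic and has property (T). The surface
fibers over $\PP^1$, and one fiber is pinched along a pants decomposition whose pants have finite image in
the fundamental group. The main step is a Dehn filling theorem in which some twists are given order $5$.
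\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a smooth connected complex projective variety with universal cover $\tZ$. If $\pi_1(Z)$ is
infinite, then $\tZ$ is not compact, and one expects it to carry many holomorphic functions. In this paper we
show that it can fail to carry any. The example comes from asking how much of a surface group can survive when
the pants in a pants decomposition are made finite.

\subsection{Shafarevich's question}

Shafarevich \cite[IX.4.3]{Shafarevich} asked whether $\tZ$ is always holomorphically convex; see
\cite{Kollar} for background. Eyssidieux--Katzarkov--Pantev--Ramachandran \cite{EKPR} proved that it is when
$\pi_1(Z)$ is linear, and counterexamples to the general statement were found recently
\cite{OpenAISurface,OpenAIFourfold}.

A noncompact holomorphically convex manifold has nonconstant holomorphic functions. A much weaker question
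therefore remains: if $\pi_1(Z)$ is infinite, must $\tZ$ have at least one? Our main theorem says no.

\begin{maintheorem}
\label{main:functions}
There is a smooth connected complex projective surface $Z$ such that $\pi_1(Z)$ is an infinite Gromov
hyperbolic group and every holomorphic function on $\tZ$ is constant.
\end{maintheorem}

The absence of functions forces the group to be very rigid.

\begin{maintheorem}
\label{main:rigid}
For $Z$ as in Theorem \ref{main:functions}, the group $\pi_1(Z)$ has Kazhdan's property (T), and every
homomorphism $\pi_1(Z)\to\GL_n(\C)$ has finite image.
\end{maintheorem}

We do not know an earlier example of an infinite hyperbolic K\"ahler group with property (T).

\subsection{Finite pants}

Boggi--Putman--Salter \cite{BPS} proved that the rational homology of a finite branched cover of a surface is
spanned by lifts of loops that lie in pairs of pants. In their sharper form, it is spanned by the lifts of
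loops in the pants of one decomposition together with the lifts of the mapping class group orbits of its curves.
The proof uses Hodge theory for an algebraic family of curves.

One can ask for a nonabelian version. Let $Z\to\PP^1$ be a family of curves, and suppose that one fiber is
pinched along a pants decomposition in which each pair of pants has finite image in $\pi_1(Z)$. Must the
whole fiber have finite image? We show in \S\ref{section:surface} that if the general fiber generates
$\pi_1(Z)$, then such a family has no nonconstant holomorphic functions on its universal cover. It is easy to
write down candidates. The difficulty is to prove that one of them has infinite fundamental group, since by
\cite{EKPR} no linear representation can detect this.

\subsection{A filling theorem}
\label{section:fillingstatement}

The quotient $\R^2/(\Z^2\rtimes\{\pm1\})$ is a flat sphere with four cone points. Give the image of $0$ orbifold
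order $3$ and the other three order $2$, and let $S$ be the orbifold universal cover. This is a plane tiled by
unit squares, with six squares around each vertex. Let $\Aff$ be its group of orientation-preserving affine
automorphisms. The derivative $a\mapsto\bar a$ gives an exact sequence
\[1\longrightarrow F\longrightarrow\Aff\longrightarrow\PSL_2(\Z)\longrightarrow1,\]
where $F$ is the deck group.

A {\em direction} is a primitive vector $u\in\Z^2$, up to sign. A {\em spine} of direction $u$ is a component of the
union of the saddle connections parallel to $u$. It is a trivalent tree. The {\em twist} about a spine $\sigma$ of
direction $u$ is the element $T_\sigma\in\Aff$ that fixes $\sigma$ pointwise and has derivative
$w\mapsto w+\det(w,u)u$.

\begin{maintheorem}
\label{main:filling}
The following holds for all sufficiently large $R$. Let $\Gamma<\Aff$ have finite index. Choose a
$\Gamma$-invariant set of directions, called {\em special}, such that $|\det(u,u')|\geq R$ for distinct special $u$
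and $u'$. Choose a $\Gamma$-invariant positive integer $N(\sigma)$ for each spine such that
$T_\sigma^{N(\sigma)}\in\Gamma$ and
\[N(\sigma)=5\ \text{ if $\sigma$ has special direction},\qquad N(\sigma)\geq R\ \text{ otherwise}.\]
Let $\Lambda$ be the subgroup generated by all the $T_\sigma^{N(\sigma)}$. Then $\Gamma/\Lambda$ is an infinite
hyperbolic group.
\end{maintheorem}

\begin{remark}
The number $5$ is forced on us from both sides. It makes the pants finite because the $(2,3,5)$ triangle group is
finite, while the proof of Lemma \ref{lemma:key} needs a number greater than $4$.
\end{remark}

\subsection{Relationship to previous work}

The theorems of \cite{OpenAISurface,OpenAIFourfold} give a surface whose universal cover is not holomorphically
convex and a fourfold with large fundamental group whose universal cover is not Stein. Failure of convexity does not
by itself rule out nonconstant functions, and we use neither result. Hu--Wu \cite{HuWu} constructed projective
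surfaces whose fundamental groups are infinite and have trivial profinite completion. Their universal covers are Stein.

The plan of looking for a singular fiber whose components have finite image, and of obtaining the group by killing
powers of vanishing cycles, is due to Bogomolov--Katzarkov \cite{BK}. Eyssidieux--Funar \cite{EF} showed that most of
the original candidates have holomorphically convex universal covers.

For quotients of mapping class groups by {\em large} powers of twists, see Dahmani--Hagen--Sisto \cite{DHS}. Their
method does not apply to our special twists, which do not form a rotating family with large angles. Our use of straight
lines was suggested by the small cancellation theory of Lee--Sakuma \cite{LeeSakuma} for $2$-bridge links, and by the
work of Dowdall--Durham--Leininger--Sisto \cite{DDLS} on extensions of Veech groups.

\subsection{Outline}

In \S\ref{section:flat} we study a single special direction, and in \S\ref{section:space} we describe a $\CAT(-1)$
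space on which $\Aff$ acts. We analyze van Kampen diagrams of bounded size in \S\ref{section:diagrams}, and deduce
Theorem \ref{main:filling} in \S\ref{section:filling}. Theorems \ref{main:functions} and \ref{main:rigid} are proved in
\S\ref{section:surface}. The letter $C$ denotes a constant, possibly different at each occurrence, that does not depend on
$R$, $\Gamma$, $N$, or the loop being discussed.

\section{Straight lines and dodecahedra}
\label{section:flat}

This section proves the three facts about $S$ that we will need.

\subsection{Notation}

The plane $S$ is $\CAT(0)$. The spines of direction $u$ cut it into {\em strips}, which have width $1$ for the transverse
measure $|\det(\cdot,u)|$. Let $\cT_u$ be the dual tree, whose vertices are the spines and whose edges are the strips. The
following are immediate from the tiling.
\begin{itemize}
\item Closed strips are convex, and geodesics in $S$ project to geodesics in $\cT_u$.
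\item Two distinct strips of direction $u$ meet in at most one edge of a spine.
\item Three strips of direction $u$ meet at each vertex. For $s\neq u$, each of them contains the initial segment of
exactly one saddle connection of direction $s$ at that vertex.
\item If $\sigma$ and $\sigma'$ bound a common strip, then $T_\sigma$ and $T_{\sigma'}$ commute, and
$T_\sigma T_{\sigma'}^{-1}\in F$ translates that strip by $\pm u$. Nonzero powers of twists about distinct spines commute
only in this case.
\end{itemize}
A {\em spine path} is a geodesic in a spine that joins two vertices. It is {\em straight} if it runs along one side of a
single strip, as is the case for a single edge. A {\em chain} of length $n$ is a concatenation of $n$ spine paths. By the third
item above, a spine path of direction $s\neq u$ never backtracks in $\cT_u$.

Let $K_u$ be the group generated by the $T_\sigma^5$ with $\sigma$ of direction $u$. For $k\in K_u$, let $\|k\|$ be its word
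length with respect to the set of all the elements $T_\sigma^{5j}$ with $j\in\Z$. This is invariant under conjugation. All
directions are equivalent under $\Aff$, so in the proofs we take $u$ to be vertical.

\subsection{The quotient surface}

Let $K_0<F$ be generated by the fifth powers of the unit translations of the vertical strips. Then
$K_u=K_0\rtimes\langle T_\sigma^5\rangle$ for any vertical spine $\sigma$.

Take copies of the $1$-skeleton of a dodecahedron with unit edges. Join them in the pattern of a tree by flat cylinders of
circumference $5$ and width $1$, attaching one end of a cylinder to each pentagon and lining up the vertices at the two ends.
This gives an oriented flat surface $\oS$ with universal cover $S$. Killing the cores of the cylinders turns $\oS$ into a tree of
spheres, so these cores normally generate $\pi_1(\oS)$. Thus $\oS=S/K_0$. In particular, $K_0$ and $K_u$ are torsion-free. Let
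$\overline{\cT}$ be the tree whose vertices are the dodecahedra and whose edges are the cylinders.

\begin{lemma}
\label{lemma:girth}
Suppose that a nontrivial $k\in K_u$ preserves a direction $s\neq u$. Then $k$ has translation length at least $5$ on $\cT_s$.
\end{lemma}
\begin{proof}
The derivative of $k$ is a vertical shear preserving $s$, so $k\in K_0$. Represent $k$ by a closed geodesic in $\oS$. Its
translation length on $\cT_s$ is the transverse measure of this geodesic, which is at least the total length of its vertical
segments. If it crosses no cylinder, then it is vertical and has length at least $5$.

Otherwise it projects to a nonconstant closed path in the tree $\overline{\cT}$, which backtracks at least twice. At a backtrack, the
geodesic enters a dodecahedron through a pentagon, follows a reduced edge path, and leaves through the same pentagon. Since strips
are convex, this edge path is not contained in the pentagon. It therefore has length at least $4$, and the total is at least $8$.
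\end{proof}

\subsection{Short chains}

The following lemma is the heart of the paper. The point is that a line in $\oS$ is determined, up to twisting, by the sequence of
cylinders it crosses.

\begin{lemma}
\label{lemma:key}
Let $k\in K_u$. Suppose that a vertex $p$ is joined to $kp$ by a chain of length $n\geq1$ in which every path of direction $u$ is
straight. Then $\|k\|\leq Cn$.
\end{lemma}
\begin{proof}
Multiplying $k$ by a power of $T_\sigma^5$ with $p\in\sigma$, we can assume that $k\in K_0$. The chain projects to a loop in $\oS$
representing $k$. Define the {\em cost} of a loop in $\oS$ to be the norm of the element it represents. A loop inside a cylinder
represents some $T_\sigma^{5j}T_{\sigma'}^{-5j}$, so it costs at most $2$. A loop of length $\ell$ in a dodecahedron thus costs at most
$C(\ell+1)$. At a cost of $2n$, we can assume that each vertical path in our chain has length at most $4$.

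The loop projects to a closed path in $\overline{\cT}$. Freely reducing this path matches up its cylinder crossings by disjoint chords
in a disk. No nonvertical spine path backtracks in $\overline{\cT}$, since the three pentagons at a vertex are distinct. Hence no chord
has both ends on one spine path, and the chords between two given spine paths are consecutive. Call such a family of chords a {\em band}.
The bands are the edges of a simple outerplanar graph with $n$ vertices, so there are at most $2n$ of them.

A band consists of two paths $\alpha$ and $\alpha'$, of constant slopes $\theta$ and $\theta'$, that cross the same cylinders
$c_1,\ldots,c_\ell$. Join their initial points by a path of length at most $3$ in a pentagon, and do the same for their terminal points.
This cuts our loop into one loop for each band and at most $2n+1$ further loops. Each of the latter lies in one dodecahedron, and their
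total length is at most $Cn$. It is therefore enough to show that the loop of a band costs at most $6$.

The pentagons of $c_i$ and $c_{i+1}$ meet in a single edge, and both $\alpha$ and $\alpha'$ pass through this closed edge. Join the two
points of passage inside the edge. This cuts the loop into one loop in each cylinder. The first and the last cost at most $2$ each. For
$1<i<\ell$, let $j_i$ be the winding number of the loop in $c_i$. Since both connecting segments have length at most $1$,
\[|5j_i-(\theta-\theta')|\leq2.\]
An interval of length $4$ contains at most one multiple of $5$, so the $j_i$ are all equal to one integer $j$.

Lift the parts of $\alpha$ and $\alpha'$ in $c_2,\ldots,c_{\ell-1}$ so that they start on the same edge of a spine $\sigma$. The element
$T_\sigma^{5j}$ descends to a map of $\oS$ that fixes the dodecahedra pointwise and twists each cylinder $j$ times. It therefore carries
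the lift of $\alpha'$ to a path that ends on the same edge as the lift of $\alpha$. Let $\sigma'$ be the spine containing this edge. The
middle part of the band then represents $(T_\sigma^{-5j}T_{\sigma'}^{5j})^{\pm1}$, which costs at most $2$.
\end{proof}

\subsection{Long chains}

\begin{lemma}
\label{lemma:growth}
There are $g\in F$ and a vertex $p$ such that every chain from $p$ to $g^jp$ has length at least $j/2$.
\end{lemma}
\begin{proof}
Form a path of three saddle connections of directions $(3,1)$, $(3,16)$, and $(3,1)$ that does not backtrack in the vertical tree $\cT_u$.
Let $p$ be its initial vertex, and let $g\in F$ take the first oriented saddle connection to the third. The path from $p$ to $g^jp$ projects
to a geodesic in $\cT_u$ made of $2j$ blocks of three strips. As in the previous proof, a spine path that crosses a whole block has slope
within $2$ of the slope of that block. The two slopes differ by $5$, so no spine path crosses two consecutive blocks. Each spine path thus
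covers at most $7$ of the $6j$ edges.
\end{proof}

\section{A negatively curved model}
\label{section:space}

In this section we construct the complex in which we will draw van Kampen diagrams.

\subsection{A ball quotient}

Label five points on $\PP^1$ by $1,2,3,4,z$ and give them the weights $\frac1{18}(8,8,8,11,1)$. Let $D_{ij}\subset\oM_{0,5}$ be the curve
where $i$ and $j$ collide. These weights satisfy the integrality condition of Deligne--Mostow \cite{DM}; see also \cite{Thurston}. Their
theorem says that contracting $D_{14}$, $D_{24}$, and $D_{34}$ gives a compact quotient of the complex hyperbolic plane $\mathbb B^2$ by a
lattice. The quotient map has branching order $2$ along $D_{1z},D_{2z},D_{3z}$, order $3$ along $D_{4z}$, and order $9$ along
$D_{12},D_{13},D_{23}$. The symmetric group on $\{1,2,3\}$ acts on this orbifold by isometries.

Let $\mathcal H\subset\mathbb B^2$ be the union of the complex lines with branching order $9$. Two of them can only meet over a contracted
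point. The stabilizer of such a point acts on the sphere of complex tangent directions as the $(2,2,9)$ triangle group, so exactly two of
these lines pass through it and they are orthogonal. Normalize the sectional curvature to be at most $-1$, and let $X$ be the metric
completion of the universal cover of $\mathbb B^2\setminus\mathcal H$. Allcock \cite[\S3]{Allcock} proved that for such a locally finite
orthogonal arrangement, $X$ is $\CAT(-1)$. We call the lifts to $X$ of the lines in $\mathcal H$ the {\em mirrors}.

Forgetting $z$ exhibits the quotient of $\mathbb B^2\setminus\mathcal H$ as the universal $(2,2,2,3)$ orbifold over $\mathcal M_{0,4}$. After
dividing by the symmetric group, its orbifold fundamental group is $\Aff$. Thus $\Aff$ acts cocompactly on $X$, and it acts properly on the
complement of the mirrors. The meridians of the mirrors are the elements $T_\sigma^2$. So the mirrors are indexed by the spines, and the mirror
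$L_\sigma$ is the fixed set of each nontrivial power of $T_\sigma$. The following hold for a sufficiently small $\eta>0$, which we now fix.
\begin{enumerate}[(X1)]
\item If distinct mirrors $L_\sigma$ and $L_{\sigma'}$ come within $100\eta$ of each other, then they cross at one point. Their twists then
commute, so $\sigma$ and $\sigma'$ bound a common strip. Near the crossing, the complement of the mirrors has coordinates
$(r,\theta,r',\theta')$. Here $r$ and $r'$ are the distances to the two mirrors, and $\theta,\theta'\in\R$ are the angles around them, which are
translated by $T_\sigma$ and $T_{\sigma'}$ respectively.
\item Define the {\em shell} of $L_\sigma$ to be the set of points at distance between $\eta$ and $3\eta$ from $L_\sigma$ and at least $\eta$
from all other mirrors. The shell is simply connected.\footnote{Its quotient by the stabilizer of $\sigma$ has the homotopy type of a circle
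bundle over a disk with cone points of orders $2$ and $3$. The fundamental group of this bundle is $\langle T_\sigma\rangle\times(\Z/2*\Z/3)$,
which is that stabilizer.}
\item There is $\epsilon_0>0$ such that an element of $\Aff$ moving a point less than $\epsilon_0$ fixes a point within $\eta$ of it.
\item Let $h\neq1$ fix a segment of length $1$. Then either $h$ is a power of some $T_\sigma$ and a point of the segment lies more than $5\eta$
from all mirrors other than $L_\sigma$, or $h$ has finite order and a point of the segment lies more than $5\eta$ from all mirrors.
\end{enumerate}
Items (X3) and (X4) follow from cocompactness and the local structure of the ball quotient.

\subsection{The complex}

Set $\epsilon=\eta/100$. Choose an $\epsilon/10$-dense set $\cV\subset X$ consisting of finitely many free $\Aff$-orbits. Let $\cC$ be the
$2$-complex with vertex set $\cV$ that has an edge for each ordered pair, and a triangle for each ordered triple, of diameter at most
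$\epsilon$. It is not locally finite. Since $X$ is $\CAT(-1)$, a loop of length $m$ in $\cC$ bounds a disk with at most $Cm$ triangles.

Fix an $\Aff$-equivariant map $p$ from $\cV$ to the vertices of $S$.

\begin{lemma}
\label{lemma:dictionary}
Let $x,x'\in\cV$.
\begin{enumerate}[(a)]
\item If $x$ and $x'$ are adjacent, then $p(x)$ and $p(x')$ are joined by a chain of at most $C$ straight paths.
\item If $x$ and $x'$ lie within $4\eta$ of $L_\sigma$, then $p(x)$ and $p(x')$ are joined by a chain consisting of one path in $\sigma$ and at
most $C$ saddle connections.
\end{enumerate}
\end{lemma}
\begin{proof}
There are finitely many orbits of pairs consisting of a vertex and a mirror within $4\eta$ of it. This gives (b). For (a), let $H$ be the group
generated by the twists about the at most two mirrors within $4\eta$ of $x$. Up to the action of $\Aff$, and up to replacing $x'$ by $hx'$ with
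$h\in H$, there are finitely many adjacent pairs. An element of $H$ either fixes the relevant spine pointwise or translates a side of the
relevant strip along itself. It thus adds only one straight path to the chain.
\end{proof}

\subsection{The quotient}

Now let $\Gamma$, $N$, and $\Lambda$ be as in Theorem \ref{main:filling}. A mirror is {\em special} if its direction is. By a {\em generator}
we mean an element $T_\sigma^{jN(\sigma)}$ with $j\in\Z$. Let $\cC_\Lambda$ be obtained from $\cC/\Lambda$ by attaching a monogon along the edge
from $x$ to $\lambda x$ whenever $\lambda$ is a generator and $x$ is within $\epsilon/2$ of its mirror. This complex is simply connected.

A loop in $\cC_\Lambda$ lifts to a path in $\cC$ from some $x$ to $\lambda x$, and we call $\lambda\in\Lambda$ its {\em holonomy}. Its {\em area}
is the least number of cells in a van Kampen diagram for it. The group $\Gamma/\Lambda$ acts freely on the vertices of $\cC_\Lambda$ with finitely
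many orbits, and each vertex has finitely many neighbors. So $\Gamma/\Lambda$ is quasi-isometric to the $1$-skeleton of $\cC_\Lambda$.

\section{Diagrams of bounded size}
\label{section:diagrams}

Fix $x_0\in\cV$ more than $5\eta$ from all mirrors. Call $a\in\Aff$ {\em remote} if the vector $\bar a^{-1}u$ has Euclidean length at least
$\sqrt R/2$ for every special direction $u$. This section is devoted to the following result. It is important that $C$ does not depend on $A$.

\begin{proposition}
\label{proposition:local}
For every $A$, the following hold once $R$ is sufficiently large. Let $\gamma$ be a loop in $\cC_\Lambda$ with holonomy $\lambda$ whose length
$m\geq1$ and area are both at most $A$.
\begin{enumerate}[(a)]
\item The element $\lambda$ is a product of at most $Cm$ generators.
\item If $\gamma$ stays more than $4\eta$ from all nonspecial mirrors, then $\lambda=1$ or $\lambda\in K_u$ for some special $u$. If $\gamma$ stays
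within $\eta$ of a nonspecial mirror and more than $4\eta$ from all other mirrors, then $\lambda$ is a generator.
\item Suppose that $\gamma$ lifts to a path $\beta\alpha$, where $\beta$ starts at $ax_0$ for a remote $a$ and stays more than $4\eta$ from all
mirrors. Then the images under $p$ of the endpoints of $\beta$ are joined by a chain of length at most $C(|\alpha|+1)$.
\end{enumerate}
\end{proposition}

We fix $A$ and consider a sequence of such loops with $R\to\infty$. It is enough to prove the conclusions along a subsequence, and we will pass to
subsequences without comment. {\em Bounded} means bounded along the sequence.

\subsection{Fillings and cuts}

A {\em filling} of $\gamma$ consists of a disk $D$ with finitely many punctures, a holonomy homomorphism from its fundamental group to $\Lambda$, and
an equivariant map $f$ from its universal cover to $X$ that restricts to a lift of $\gamma$ on $\partial D$. We require that the holonomy around each
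puncture be a generator, and that $f$ tend to a point of the corresponding mirror at that puncture. A van Kampen diagram gives a filling with one
puncture in each monogon: make the edges geodesic and cone off the cells.

A {\em cut} of a filling is an equivariant choice of a subsurface $V_L$ of the universal cover for each nonspecial mirror $L$ such that
\begin{itemize}
\item $f(V_L)$ lies within $3\eta$ of $L$, and the closure of the complement of $V_L$ is mapped at least $\eta$ from $L$; and
\item the frontiers $\partial V_L$ project to finitely many {\em curves} in $D$ that are in general position.
\end{itemize}
The curves divide $D$ into {\em regions}, whose {\em sides} meet at {\em corners}. The {\em depth} of a region is the number of $V_L$ containing a
lift of it. By (X1) this is $0$, $1$, or $2$, and the four corners at a crossing have depths $0,1,2,1$. Regions of depth $0$ are called {\em faces}.
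The special punctures are exactly the ones that lie in faces. When we say that a region is a disk, we ignore the punctures.

We consider sequences of cut fillings in which the punctured disk and the curves are fixed, and in which $f$ is uniformly Lipschitz on the faces and on
the curves. Such a sequence exists. Indeed, start with van Kampen diagrams of the same shape, and let $V_L$ be a regular neighborhood of the union of the
cells that come within $2\eta$ of $L$. Let $b$ be the number of endpoints of curves on $\partial D$. Then $b$ is at most $4$ times the number of
vertices of $\gamma$ within $3\eta$ of a nonspecial mirror.

Among all such sequences that agree with this one on $\partial D$, choose one with the fewest crossings, and subject to this the fewest curves.

\begin{lemma}
\label{lemma:onedirection}
If a face is a disk, then its holonomy is trivial or lies in $K_u$ for a single special direction $u$.
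\end{lemma}
\begin{proof}
The holonomy is generated by loops around the punctures, which are joined to each other by paths of bounded length in the face. The group $\Aff$ acts
properly and cocompactly outside the $\eta$-neighborhoods of the mirrors. So if a path of bounded length runs from one such neighborhood to another
and avoids all of them in between, then the determinant of the two directions is bounded. A path in a face only enters the neighborhoods of special
mirrors. For large $R$, consecutive ones along it must therefore have the same direction.
\end{proof}

\subsection{Regions with few corners}

\begin{lemma}
\label{lemma:corners}
Let $\Omega$ be a region that is a disk and does not meet $\partial D$. Then $\Omega$ does not have exactly one corner. If no side of $\Omega$ begins and
ends at the same crossing, then $\Omega$ has at least $4$ corners, and at least $5$ if it is a face.
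\end{lemma}
\begin{proof}
We first describe a way to remove two crossings. Let $\alpha\subset\partial V_L$ be a lifted side of a face that joins two crossings, distinct in $D$.
Call $\alpha$ {\em inessential} if both are crossings with the same $\partial V_{L'}$. In that case $f(\alpha)$ is a path of bounded length in the shell of
$L$ with both ends near the point $L\cap L'$. By (X2), it is homotopic within the shell to a path that lies within $3\eta$ of $L'$. The homotopy can be taken to be bounded,
since $\Aff$ acts properly and cocompactly away from the mirrors. Extend it to a homotopy of $f$ supported near $\alpha$, and add a band along $\alpha$ to $V_{L'}$. This
removes both crossings. By minimality, there are no inessential sides.

\smallskip\noindent{\em No corners.}
Here $\partial\Omega$ is a closed curve in some $\partial V_L$, with $L=L_\sigma$. If $\Omega$ is a face, then its holonomy preserves $\sigma$, so it is trivial by
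Lemmas \ref{lemma:onedirection} and \ref{lemma:girth}. Otherwise its holonomy is a power of $T_\sigma^{N(\sigma)}$, multiplied by a generator fixing $L'$ if the
curve lies inside a second subsurface $V_{L'}$. The curve has bounded length and stays $\eta$ away from $L$, so it winds a bounded amount around $L$. Since
$N(\sigma)\geq R$, the power of $T_\sigma$ is trivial.

In every case, (X1) and (X2) let us redefine $f$ on $\Omega$ so that it stays between $\eta$ and $3\eta$ from $L$. We avoid the $\eta$-neighborhoods of all other
mirrors except for $L'$ when it is present, in which case we use one puncture on $L'$. The curve can now be erased, contradicting minimality.

\smallskip\noindent{\em Faces.}
Suppose that $\Omega$ is a face with $1\leq c\leq4$ corners and holonomy $\lambda$. Its sides lift to a sequence of mirrors $L_0,\ldots,L_c=\lambda L_0$ in which
consecutive terms cross. By (X1), this is a path of length $c$ in $\cT_s$ for a nonspecial direction $s$. Lemmas \ref{lemma:onedirection} and \ref{lemma:girth} give
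$\lambda=1$. We thus have a closed path in a tree. So $c\neq1$ and the path backtracks, which gives an inessential side.

\smallskip\noindent{\em Depth $1$.}
Let $\Omega$ lift into $V_L$. Its sides alternate between $\partial V_L$ and the frontiers of other subsurfaces, so it has an even number of corners. Its holonomy is
a power of the twist about $L$, which preserves each mirror crossing $L$. If it has two corners and they are at distinct crossings, then its side on $\partial V_L$ is therefore
inessential.

\smallskip\noindent{\em Depth $2$.}
Let $\Omega$ lift into $V_L\cap V_{L'}$. Its sides alternate between $\partial V_L$ and $\partial V_{L'}$, so again the number of corners is even. Suppose that there
are just two sides, $\alpha\subset\partial V_L$ and $\alpha'\subset\partial V_{L'}$. In the coordinates of (X1), the change in $\theta$ along $\alpha$ and the change in
$\theta'$ along $\alpha'$ are bounded. Draw an arc across $\Omega$ between its corners. Map it to a path in both shells along which $\theta$ changes as it does on $\alpha$,
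and $\theta'$ changes as it does on $\alpha'$. This path can be taken to have bounded length.

The holonomy of $\Omega$ is the product of a generator fixing $L$ and one fixing $L'$. The loop formed by the arc and $\alpha$ has the second of these as its holonomy. It can
thus be filled at distance at least $\eta$ from $L$, using one puncture on $L'$. The other half of $\Omega$ is symmetric. We can now pull $V_L$ and $V_{L'}$ apart along the
arc. This removes two crossings, a contradiction.
\end{proof}

\begin{lemma}
\label{lemma:arcs}
Every curve is an embedded arc with both ends on $\partial D$. Consequently every region is a disk, and there are at most $20b$ crossings.
\end{lemma}
\begin{proof}
If not, then there is an embedded loop that is either a closed curve or a subarc of a curve beginning and ending at a self-crossing. Let $D'$ be an innermost disk bounded by such
a loop. The curves inside $D'$ are embedded arcs ending on $\partial D'$, so all regions in $D'$ are disks.

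Suppose that a side of one of these regions begins and ends at the same crossing. It must then be all of $\partial D'$. No curve can enter $D'$, since it would have to close up
into a smaller loop. So $D'$ is a region with one corner, which Lemma \ref{lemma:corners} forbids. By that lemma, every region in $D'$ therefore has at least $4$ corners. Give every
corner angle $\pi/2$, and write $c(\Omega)$ for the number of corners of $\Omega$. The Gauss--Bonnet formula for $D'$ gives $\sum_{\Omega\subset D'}(4-c(\Omega))\geq3$, a contradiction.

Now apply Gauss--Bonnet to $D$, counting the corners on $\partial D$ as well. We get $\sum_\Omega(4-c(\Omega))=4$. At most $b+1$ regions meet $\partial D$, so
\[\sum_{\Omega\cap\partial D=\emptyset}(c(\Omega)-4)+\sum_{\Omega\cap\partial D\neq\emptyset}c(\Omega)\leq4b.\]
All terms are nonnegative, and the term of a face is at least $c(\Omega)/5$. Each crossing is a corner of exactly one face, so there are at most $20b$ crossings.
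\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{proposition:local}]
For (a), Lemma \ref{lemma:arcs} shows that there are at most $Cm$ regions, with at most $Cm$ sides in total. The element $\lambda$ is a product of conjugates of their holonomies. The
holonomy of a region of positive depth is a product of at most two generators.

The boundary of a face consists of subpaths of $\gamma$ and of sides that each stay within $3\eta$ of one nonspecial mirror. Replace the corners by nearby vertices and apply Lemma
\ref{lemma:dictionary}. This turns the boundary into a chain in which every path of special direction is straight. These chains have total length at most $Cm$. By Lemmas
\ref{lemma:onedirection} and \ref{lemma:key}, the faces thus contribute at most $Cm$ generators.

In both cases of (b) no curve meets $\partial D$, so by Lemma \ref{lemma:arcs} there are no curves. In the first case $D$ is a face, and we apply Lemma \ref{lemma:onedirection}. In the second it is a
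region of depth $1$.

In (c) we have $b\leq C(|\alpha|+1)$, and $\beta$ lies on the boundary of a single face. This face has no punctures. Indeed, otherwise a path of bounded length would run from $ax_0$ to the
$\eta$-neighborhood of a special mirror while avoiding all other such neighborhoods. Then $\bar a^{-1}u$ would be bounded for some special $u$, and $a$ would not be remote. The boundary of
the face therefore lifts to a closed loop in $X$. Its part outside $\beta$ consists of subpaths of $\alpha$ and at most $C(|\alpha|+1)$ sides, so Lemma \ref{lemma:dictionary} gives the chain.
\end{proof}

\section{The filling theorem}
\label{section:filling}

We now prove Theorem \ref{main:filling}. We need two standard results. The first is Olshanskii's polygon lemma \cite[Lemma 25]{Olshanskii}.

\begin{lemma}
\label{lemma:polygon}
For all $\delta,\ell>0$ there is $c$ with the following property. In a $\delta$-hyperbolic geodesic space, a geodesic $n$-gon of perimeter greater than $cn$ has two distinct sides that contain
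segments of length at least $\ell$ whose corresponding endpoints are at most $13\delta$ apart.
\end{lemma}

The second is Gromov's local-to-global principle, in the form proved by Papasoglu \cite{Papasoglu}; see also \cite[Appendix A]{Ollivier}.

\begin{theorem}
\label{theorem:localglobal}
For every $c$ there are $A$ and $c'$ with the following property. Consider a simply connected $2$-complex whose cells have at most three sides. If every loop of area at most $A$ satisfies
$\mathrm{area}\leq c\cdot\mathrm{length}$, then every loop satisfies $\mathrm{area}\leq c'\cdot\mathrm{length}$.
\end{theorem}

\subsection{From generators to area}

\begin{lemma}
\label{lemma:area}
For every $A$, if $R$ is sufficiently large then every loop in $\cC_\Lambda$ of length $m$ and area at most $A$ has area at most $Cm$.
\end{lemma}
\begin{proof}
We can assume that $m\leq A$. By Proposition \ref{proposition:local}(a), the holonomy of our loop $\gamma$ is a product of $k\leq Cm$ generators. Consider fillings of $\gamma$ with at most $k$ punctures,
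together with a tree $\tau\subset D$ that is rooted at the basepoint of $\partial D$, has the punctures as its leaves, and has geodesic edges. We can assume that $\tau$ has at most $2k$ edges. Choose such
a tree whose length $|\tau|$ in $X$ is within $1$ of the infimum. Cutting along $\tau$ gives a geodesic polygon in $X$ with at most $m+4k$ sides. Filling this polygon in $\cC$ shows that $\gamma$ has area at
most $C(m+k+|\tau|)$. We must prove that $|\tau|\leq C(m+k)$.

Each edge of $\tau$ gives two sides of the polygon. They are identified by the holonomy $h$ around the part of $\tau$ beyond that edge. Let $\delta$ be a hyperbolicity constant for $X$ and let $\ell$ be a
large constant depending only on $X$. Call a segment of length $\ell$ in an edge {\em bad} if $h$ moves each of its points at most $26\delta+1$.

\smallskip\noindent{\em Step 1. If there are no bad segments, then $|\tau|\leq C(m+k)$.}
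Otherwise Lemma \ref{lemma:polygon} gives two segments of length at least $\ell$ on distinct sides that are $13\delta$-close. Both come from $\tau$, since the edges of $\gamma$ are short. Suppose that they
come from different edges of $\tau$. Join their midpoints across the polygon. This creates a cycle containing half of one segment, and deleting that half gives a much shorter tree. So they come from the same
edge. If two corresponding points were more than $13\delta+1$ apart along this edge, then the same exchange would shorten $\tau$ by more than $1$. Hence we have a bad segment.

\smallskip\noindent{\em Step 2. There are no bad segments.}
Otherwise choose a bad segment $\xi$ as far from the root as possible, and let $h$ be its holonomy. If $h=1$, then we can delete everything from $\xi$ onward, so $h\neq1$. Let $q$ be the far end of $\xi$. The part of
$\tau$ beyond $q$ is a tree of the same kind for the short path from $q$ to $hq$. It is within $1$ of being shortest and has no bad segments. By Step 1, this short path gives a loop in $\cC_\Lambda$ with holonomy $h$ and
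area at most $C(k+1)$.

Since $X$ is $\CAT(-1)$ and $\ell$ is large, $h$ acts on the middle half of $\xi$ as a translation by some amount $t$ with $|t|\leq26\delta+1$, up to an error that is as small as we like. Suppose that
$|t|\geq\epsilon_0/2$. A power $h^j$ with $|j|\leq C$ then moves the midpoint of $\xi$ to within $1$ of a point of $\xi$ at least $10$ closer to the root. Replace the part of $\tau$ beyond the midpoint by its
image under $h^j$. This does not change the total holonomy $h$ of that part, and it shortens $\tau$ by at least $9$, a contradiction.

So $|t|<\epsilon_0/2$. By (X3), the element $h$ fixes a long segment near $\xi$. Choose a vertex $x$ within $\epsilon/2$ of the point given by (X4). The edge from $x$ to $hx$ gives a loop of area at most
$C(k+1)\leq CA$, and we apply Proposition \ref{proposition:local}(b) to it with $CA$ in place of $A$. Since the groups $K_u$ are torsion-free, $h$ does not have finite order. So $h$ is a power of a twist. If the twist
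is nonspecial, then $h$ is a generator. If it is special, then $h$ lies in some $K_u$, and looking at derivatives shows again that $h$ is a generator. We can therefore replace everything beyond the midpoint of $\xi$ by
a short edge ending at one puncture. This shortens $\tau$ by more than $1$, a contradiction.
\end{proof}

\subsection{Hyperbolic and infinite}

\begin{proof}[Proof of Theorem \ref{main:filling}]
We must show that $\Gamma/\Lambda$ is hyperbolic and infinite when $R$ is large. By Lemma \ref{lemma:area} and Theorem \ref{theorem:localglobal}, the complex $\cC_\Lambda$ satisfies a linear isoperimetric inequality with a
constant independent of $R$. Its $1$-skeleton is thus $\delta'$-hyperbolic for some $\delta'$ independent of $R$ \cite[III.H.2.9]{BH}, and $\Gamma/\Lambda$ is hyperbolic. It remains to see that this graph is unbounded.

Remote elements exist. This is clear if there are no special directions. Otherwise pick a special $u_0$, and choose $a$ with $\bar a^{-1}u_0=(\lfloor\sqrt R\rfloor,1)$. For any other special $u$, the inequality
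$|\det(u_0,u)|\geq R$ forces $\bar a^{-1}u$ to have length at least $\sqrt R/2$.

Let $g\in F$ be as in Lemma \ref{lemma:growth}, and fix an edge path $\beta_0$ from $x_0$ to $gx_0$ that stays more than $4\eta$ from all mirrors. Let $\beta$ be the bi-infinite concatenation of the paths $ag^i\beta_0$.
Since $g$ has trivial derivative, every $ag^i$ is remote. Fix $J$. For $1\leq j\leq J$, let $\alpha$ be a shortest path in $\cC_\Lambda$ from the image of $ag^{i+j}x_0$ to that of $ag^ix_0$. Together with the corresponding
part of $\beta$, it forms a loop whose length and area are at most $CJ$. For large $R$, Proposition \ref{proposition:local}(c) and Lemma \ref{lemma:growth} give
\[j\leq C(|\alpha|+1).\]
So the image of $\beta$ is a quasigeodesic at scales up to $J$, with constants independent of $J$ and $R$. For $J$ large in terms of these constants and $\delta'$, such a path is a global quasigeodesic
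\cite[Ch.~3, Th\'eor\`eme 1.4]{CDP}. The graph is therefore unbounded.
\end{proof}

\section{The surface}
\label{section:surface}

This section contains the construction of $Z$ and the proofs of Theorems \ref{main:functions} and \ref{main:rigid}.

\subsection{A criterion}

\begin{lemma}
\label{lemma:criterion}
Let $Z$ be a smooth connected projective surface and let $q\colon Z\to\PP^1$ be a surjective morphism. Assume that a general fiber is connected and that its fundamental group surjects onto $\pi_1(Z)$. Assume also that the
normalization of each component of $q^{-1}(0)$ has finite image in $\pi_1(Z)$. Then every holomorphic function on $\tZ$ is constant.
\end{lemma}
\begin{proof}
Let $f$ be holomorphic on $\tZ$. The preimage of $q^{-1}(0)$ in $\tZ$ is a union of compact curves. Let $e$ be a common multiple of their multiplicities. Make the base change $q=t^e$ over a disk and normalize. We get a normal
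surface on which $t$ vanishes to order $1$ along a union of compact curves. Work near a connected component $W$ of this union.

The function $f$ is constant on $W$, say equal to $c_0$. By normality, $(f-c_0)/t$ is holomorphic near $W$, so it too is constant on $W$. Repeating this, we find that near a general point of $W$ the function $f$ is a power
series in $t$. It follows that $df\wedge dq=0$ on all of $\tZ$.

The preimage in $\tZ$ of a general fiber is connected, so $f$ is constant on it. Thus $f$ descends to a holomorphic function on the complement of a finite set in $\PP^1$. Since $q$ is open, this function is bounded near each
missing point. It is therefore constant.
\end{proof}

\subsection{The group}

The first coordinate of a vertex of $S$ is well-defined modulo $2$, and we call it the {\em color} of the vertex. Let $F'<F$ be the index $2$ subgroup preserving colors. Then
$S/F'=\R^2/((2\Z\times\Z)\rtimes\{\pm1\})$ is a sphere with orbifold points of orders $3,3,2,2$. Let $\Delta<\PSL_2(\Z)$ be the group of derivatives of its affine automorphisms that fix these four points. This is a conjugate of
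the level $2$ congruence subgroup, and we identify it with $\pi_1(\mathcal M_{0,4})$. It is freely generated by the derivatives $\tau_1$ and $\tau_2$ of the twists in the directions $(0,1)$ and $(2,1)$. In these two directions,
each spine has vertices of a single color and both colors occur. The third cusp of $\Delta$ is horizontal and has width $4$.

Take a plane tree with a root of degree $5$, in which all leaves are at distance $\ell$ from the root and all other vertices have degree $\ell$. Let $\tau_1$ permute its edges by rotating them one step around the vertices at even
distance from the root, and let $\tau_2$ do the same for odd distance. Let $M<\Delta$ be the stabilizer of an edge at the root. The corresponding cover of $\mathcal M_{0,4}$ extends to a map
\[\PP^1\longrightarrow\oM_{0,4}.\]
It has one cusp for each vertex of the tree, of width equal to the degree, and one more cusp for the unique face, of width four times the number of edges. Place the cusp of the root at $0\in\PP^1$.

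Let $\Gamma<\Aff$ consist of the color-preserving elements with derivative in $M$, so $\Gamma/F'\cong M$. Declare the special directions to be the $M$-orbit of $(0,1)$. For a spine $\sigma$ whose direction gives a cusp of width $w$, set
\[N(\sigma)=\begin{cases}
w&\text{for the root and for the face},\\
wR\ \text{ or }\ w(R+1)&\text{for the other vertices, according to the color of $\sigma$}.
\end{cases}\]

\begin{lemma}
\label{lemma:group}
For $R$ large and $\ell$ large in terms of $R$, the group $Q=\Gamma/\Lambda$ is infinite and hyperbolic, and $F'\to Q$ is surjective.
\end{lemma}
\begin{proof}
To apply Theorem \ref{main:filling}, we only need to check the determinant condition. Let $u=(0,1)$, and suppose that $\mu\in M$ satisfies $0<|\det(u,\mu u)|<R$. Then $\mu\in\langle\tau_1\rangle\mu_0\langle\tau_1\rangle$, where $\mu_0$
belongs to a finite set, depending only on $R$, of reduced words that begin and end with powers of $\tau_2$. Since $\mu$ fixes an edge at the root, $\mu_0$ takes an edge at the root to another such edge. However, if $\ell$ is large
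then each syllable of $\mu_0$ moves the edge one step farther from the root. This is a contradiction.

Since $R$ and $R+1$ are coprime, the image of $\Lambda$ in $M$ contains the parabolic generator of every cusp. These generate $M$ because the cover has genus $0$. Thus $\Gamma=F'\Lambda$.
\end{proof}

\subsection{The orbifold}

Pull back the universal curve $\oM_{0,5}\to\oM_{0,4}$ to $\PP^1$, and let $Y$ be its minimal resolution. The four sections and the singular fibers of $Y\to\PP^1$ form a simple normal crossings divisor. If we delete the singular fibers and
give the sections orders $3,3,2,2$, then the orbifold fundamental group is $\Gamma$.

Each singular fiber is a chain of rational curves. The meridian of a component meeting a section of order $3$ is $T_\sigma^w$, where $w$ is the width of the cusp. Every spine $\sigma$ arises in this way. The meridian of any component has a
power in a group $\langle T_\sigma,T_{\sigma'}\rangle$ with $\sigma$ and $\sigma'$ adjacent, so it has finite order in $Q$. Give each component this order, and let $\cY$ be the resulting root stack. The new relations hold in $Q$ and imply that
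every $T_\sigma^{N(\sigma)}$ is trivial. Hence
\[\pi_1(\cY)=Q.\]

The fiber over $0$ is a chain of six curves, with meridians $T_\sigma^iT_{\sigma'}^{5-i}$ for $0\leq i\leq5$. These have order dividing $5$ in $Q$. Each end of the chain has three special points, of orders $2$, $3$, and a divisor of $5$. Each
of the other components has two. So every component of this fiber has finite orbifold fundamental group.

\begin{proof}[Proof of Theorem \ref{main:functions}]
We replace $\cY$ by a smooth surface using a standard device; compare \cite{KV}. Let $E$ be the direct sum of $\mathcal O$ and the tautological root line bundles on $\cY$, and let $\mathcal P=\PP(E^{\oplus3})$. No nontrivial element of a stabilizer
acts on $E$ by a scalar, so the locus in $\mathcal P$ with nontrivial stabilizers has codimension at least $3$. Its complement $\mathcal P^\circ$ is a smooth open subset of the projective coarse space of $\mathcal P$, and
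$\pi_1(\mathcal P^\circ)=\pi_1(\cY)=Q$.

Let $Z$ be a general linear section of dimension $2$ of this coarse space. It is a smooth projective surface contained in $\mathcal P^\circ$. The Lefschetz theorem for smooth quasiprojective varieties \cite[II.5.1]{GM} gives $\pi_1(Z)\cong Q$. Let
$q\colon Z\to\PP^1$ be the projection. The same theorem shows that a general fiber of $q$ is connected and that its fundamental group surjects onto $F'$, and hence onto $Q$ by Lemma \ref{lemma:group}. Each component of $q^{-1}(0)$ maps into a
component of the fiber of $\cY$ over $0$, so it has finite image in $Q$. By Lemma \ref{lemma:criterion}, every holomorphic function on $\tZ$ is constant. By Lemma \ref{lemma:group}, the group $Q$ is infinite and hyperbolic.
\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem \ref{main:rigid}]
Mok \cite{Mok} and Korevaar--Schoen \cite{KS} proved that if the fundamental group of a compact K\"ahler manifold does not have property (T), then its universal cover has a nonconstant equivariant pluriharmonic map to a Hilbert space. Some coordinate of
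such a map is a nonconstant pluriharmonic function. On the simply connected manifold $\tZ$, it would be the real part of a nonconstant holomorphic function. So $\pi_1(Z)$ has property (T).

By \cite[Theorem 1]{EKPR}, for each $n$ there is a holomorphically convex regular cover of $Z$ whose fundamental group lies in the kernel of every homomorphism $\pi_1(Z)\to\GL_n(\C)$. Holomorphic functions on this cover are constant, so it is compact. It
is thus a finite cover, and all these homomorphisms have finite image.
\end{proof}

\end{document}
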